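# Spherical objects, tilting complexes and stability conditions on Kleinian singularities of all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the minimal resolution of a Kleinian singularity of arbitrary ADE type, we classify spherical objects, presilting complexes and finite-length hearts up to spherical twists. We deduce that the space of stability conditions on the category supported on the exceptional fibre is connected. We also obtain generators for the derived autoequivalence group of every smooth projective surface of general type. This extends theorems of Ishii–Uehara and Ishii–Ueda–Uehara from type A to types D and E.

## 1. Introduction

We work over $\mathbb C$. Let $\Gamma\subset SL_2(\mathbb C)$ be finite, and put $A=\mathbb C[[x,y]]$, $(R,\mathfrak m)=A^\Gamma$ and $\Lambda=A*\Gamma$. Let $X\to\operatorname{Spec}R$ be the minimal resolution, with closed fibre $Z$ and exceptional curves $C_1,\dots,C_r$. The McKay correspondence identifies $D^b(X)$ with $D^b(\operatorname{mod}\Lambda)$.

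Let $\mathcal D\subset D^b(X)$ consist of the complexes supported on $Z$. Let $\mathcal M\subset\mathcal D$ be the heart of finite-length $\Lambda$-modules. For $\Gamma\ne1$ its simple objects $S_0,\dots,S_r$ are spherical, and $B$ denotes the group generated by their twists $\tau_0,\dots,\tau_r$.

**Theorem A.** Let $\Gamma\neq1$ be of any ADE type.

1. Every spherical object of $\mathcal D$ is $\beta\mathcal O_{C_i}(m)[n]$ for some $\beta\in B$ and integers $i,m,n$.
2. If $P\in D^b(X)$ satisfies $\operatorname{Hom}(P,P[i])=0$ for all $i>0$, then $\beta P[n]$ is a projective $\Lambda$-module for some $\beta\in B$ and $n\in\mathbb Z$.
3. Every finite-length heart of a bounded t-structure on $\mathcal D$ is $\beta\mathcal M[n]$ for some $\beta\in B$ and $n\in\mathbb Z$.
4. The space $\operatorname{Stab}(\mathcal D)$ of locally finite stability conditions is connected.

**Theorem B.** Let $\Sigma$ be any smooth projective surface of general type. Then $\operatorname{Auteq}D^b(\Sigma)$ is generated by $\operatorname{Aut}\Sigma$, $\operatorname{Pic}\Sigma$, the shift, and the twists in the sheaves $\mathcal O_C(m)$, where $C$ is a $(-2)$-curve and $m\in\mathbb Z$.

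**Corollary C.** The derived Picard group of $\Lambda$ is generated by $B$, the shift, the characters of $\Gamma$, and the automorphisms of $A$ that normalise $\Gamma$.

### Previous results

- Ishii and Uehara [IU] proved A(1) in type A. They proved Theorem B when the canonical model has only type A singularities.
- Bridgeland [Br] described one component of $\operatorname{Stab}(\mathcal D)$ in all types, and left open whether there are others. Ishii, Ueda and Uehara [IUU] proved connectedness and simple connectedness in type A. This is the local analogue of Bridgeland's conjecture for K3 surfaces.
- For the smaller, finite-type category $\langle S_1,\dots,S_r\rangle$, the corresponding problems are solved in all types by Brav–Thomas [BT], Bapat–Deopurkar–Licata [BDL] and Hara–Wemyss [HW].
- For $\mathcal D$ itself, Shimpi [Sh1] classified in all types the hearts between $\mathcal M$ and $\mathcal M[-1]$, and the bricks in $\mathcal M$. He treated complexes of arbitrary amplitude when the exceptional curve is irreducible [Sh2].
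- Iyama and Reiten [IR] asked whether the $R$-linear derived Picard group is $(\mathrm{Br}\rtimes\operatorname{Out}_R)\times\mathbb Z$, where $\mathrm{Br}$ is the affine braid group.

To my knowledge, Theorem A, Theorem B and Corollary C are new in types D and E. I do not give an independent proof that $\mathrm{Br}\to B$ is injective. Section 7 deduces this, and hence contractibility of $\operatorname{Stab}(\mathcal D)$, from a statement in the recent preprint [O]. Nothing else depends on that preprint.

### Method

The setting resembles that of Amiot and Brüstle [AB] for skew-gentle algebras. They regard a skew group algebra as an orbifold and compare its tilting objects with those of the cover. They then read derived equivalences as symmetries of the orbifold. This reaches only the tilting objects that come from the cover.

Here the orbifold is $[\operatorname{Spec}A/\Gamma]$. Theorem A(2) says that, up to twists, *every* tilting complex comes from the cover. To prove it, we contract all exceptional curves but one. The result is an orbifold whose charts are skew group algebras of smaller rank, and we simplify a complex chart by chart.

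The idea of shrinking cohomological amplitude by tilting is taken from [HW]. In affine type that process need not terminate, and when it does not, it tells us which curve to keep. Proposition 3.3, which makes this precise, is a weak form of Shimpi's classification [Sh1]; we give a direct proof.

## 2. Preliminaries

### 2.1. The standard heart

We use the following facts from [KV], [Au] and [VdB, §§3.2, 3.5].

Let $\mathcal V$ be a globally generated vector bundle on $X$ with ample determinant, with $H^1(\mathcal V^\vee)=0$, and with $\mathcal O_X$ as a summand. Such bundles exist. Put $\Pi=\operatorname{End}(\mathcal V^\vee)$. Then
$$R\Gamma(\mathcal V\otimes-):D^b(X)\to D^b(\operatorname{mod}\Pi)$$
is an equivalence, and the resulting t-structure is independent of $\mathcal V$. The algebra $\Pi$ is Morita equivalent to $\Lambda$, and $\operatorname{proj}\Pi$ is equivalent to the category of reflexive $R$-modules.

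We take $\mathcal V$ basic and identify the two derived categories. We write $H^i(E)$ for cohomology modules and $\mathcal H^i(E)$ for cohomology sheaves. Over $U=X\setminus Z$ they differ only by tensoring with $\mathcal V$.

Objects of $\mathcal M$ have cohomology sheaves only in degrees $-1$ and $0$. For $r\geq1$ the simple objects are
$$S_0=\omega_Z[1],\qquad S_i=\mathcal O_{C_i}(-1)\quad(i\geq1).$$
The heart $\mathcal M$ contains $\mathcal O_x$ for closed points $x\in Z$, $\mathcal O_{C_i}(n)$ for $n\ge-1$, and $\mathcal O_{C_i}(n)[1]$ for $n\le-2$.

The category $\mathcal D$ is 2-Calabi–Yau. With its Euler form $\chi$, the group $K_0(\mathcal D)$ is the affine root lattice. Its radical is spanned by $\delta=[\mathcal O_x]$, in which $[S_0]$ has coefficient one. Let $\Delta$ be the finite root system with simple roots $[S_1],\dots,[S_r]$. If $\operatorname{End}V=\mathbb C$ and $\operatorname{Ext}^{<0}(V,V)=0$, then $\chi(V,V)\le2$, so
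$$[V]\in(\Delta\cup\{0\})+\mathbb Z\delta.\tag{2.1}$$
Write $\delta^\perp$ for the space of real functionals on $K_0(\mathcal D)$ that vanish on $\delta$.

In inductions we allow $\Gamma=1$. Then $r=0$, $B=1$, and $\mathcal M$ has a single simple object.

### 2.2. Twists and tilts

The twist in a spherical object $V$ is defined by the triangle $R\operatorname{Hom}(V,E)\otimes V\to E\to\tau_VE$ [ST]. It acts on $K_0(\mathcal D)$ as a reflection and does not change $E$ away from $\operatorname{Supp}V$. Also $\beta\tau_V\beta^{-1}\cong\tau_{\beta V}$. Elements of $B$ are $R$-linear and fix $\delta$.

Call the hearts $\beta\mathcal M$, for $\beta\in B$, *reachable*. From now on, angle brackets denote extension closure. If $L$ is simple in a reachable heart $\mathcal A$, then
$$\tau_L\mathcal A=\langle L^\perp,L[-1]\rangle,\qquad \tau_L^{-1}\mathcal A=\langle L[1],{}^\perp L\rangle,\tag{2.2}$$
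with Hom-orthogonals taken in $\mathcal A$. Indeed, $\tau_LL=L[-1]$, and $\tau_L$ sends every other simple to its universal extension by $L$, which lies in $L^\perp$. An inclusion of hearts is an equality. The second formula is dual.

**Lemma 2.1.** Every spherical $V\in\mathcal M$ lies in the $B$-orbit of some $S_i$, so $\tau_V\in B$. The object $S_0$ lies in the orbit of $\mathcal O_{C_1}(-2)[1]$. The group $B$ is generated by the twists in the sheaves $\mathcal O_{C_i}(n)$.

*Proof.* Since $\chi(V,V)=2$, some $i$ has $\chi(S_i,V)>0$. If $V\ne S_i$, then one of $\operatorname{Hom}(S_i,V)$ and $\operatorname{Hom}(V,S_i)$ vanishes, because $\operatorname{End}V=\mathbb C$. By (2.2), one of $\tau_i^{\pm1}V$ lies in $\mathcal M$, and it is shorter than $V$. Induction proves the first claim. In particular, $B$ contains the twists in all $\mathcal O_{C_i}(n)$.

Now shorten $\mathcal O_{C_1}(-2)[1]$ in this way, using only indices $i\ge1$. Its class remains of the form $\delta-\gamma$ with $\gamma\in\Delta$. The process stops when $\gamma$ is dominant, hence is the highest root. The object is then $S_0$. This proves the other claims. ∎

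By [IU, §4], $\tau_{\mathcal O_{C_i}(-1)}\tau_{\mathcal O_{C_i}}\cong-\otimes\mathcal O_X(C_i)$. So $B$ contains tensoring by $\mathcal O_X(D)$ for every exceptional divisor $D$.

A heart $\mathcal K$ is *intermediate for* $\mathcal A$ if $\mathcal K=\langle\mathcal F,\mathcal T[-1]\rangle$ for a torsion pair $(\mathcal T,\mathcal F)$ in $\mathcal A$. Equivalently, $\mathcal A\subset\langle\mathcal K[1],\mathcal K\rangle$. In that case $\mathcal T=\mathcal A\cap\mathcal K[1]$ and $\mathcal F=\mathcal A\cap\mathcal K$. If $\mathcal A$ is reachable and $L\in\mathcal T$ is simple in $\mathcal A$, then (2.2) shows that
$$\mathcal K\text{ is intermediate for }\tau_L\mathcal A,\text{ with torsion pair }\big(\mathcal T\cap L^\perp,\ \langle\mathcal F,L[-1]\rangle\big).\tag{2.3}$$
"Intermediate" alone means intermediate for $\mathcal M$.

### 2.3. Orbifold charts

Fix $C=C_c$, with generic point $\eta$. Let $g:X\to Y$ contract all the other exceptional curves. Choose an exceptional divisor $D$ such that $\mathcal L=\mathcal O_X(D)$ is the pullback of an ample line bundle on $Y$, also written $\mathcal L$.

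Every closed point $p\in Y$ lies on $g(C)$, and $\widehat{\mathcal O}_{Y,p}\cong A^{\Gamma_p}$ for a finite group $\Gamma_p\subset SL_2(\mathbb C)$. This group is trivial for all but finitely many $p$. The minimal resolution
$$X_p=X\times_Y\operatorname{Spec}\widehat{\mathcal O}_{Y,p}$$
has fewer than $r$ exceptional curves. Write $\mathfrak m_p,\mathcal D_p,\mathcal M_p,B_p$ for its data, and $E_p$ for the pullback of $E$ to $X_p$.

**(Y1)** The bundle $\mathcal V_p$ satisfies the conditions of §2.1. Only the vanishing needs comment. The sheaf $R^1g_*\mathcal V^\vee$ has finite support, and its space of sections is a quotient of $H^1(\mathcal V^\vee)=0$, so it vanishes.

Put $E_Y=Rg_*(\mathcal V\otimes E)$. Then $R\Gamma(Y,E_Y)$ is the complex of modules attached to $E$. The completed stalk of $E_Y$ at $p$ is the complex of modules attached to $E_p$.

**(Y2)** Flat base change identifies $\mathcal D_p$ with the objects of $\mathcal D$ supported on $g^{-1}(p)$. Morphisms in either direction between such an object and any $E$ can be computed on $X_p$. By (Y1), $\mathcal M_p\subset\mathcal M$.

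**(Y3)** By Lemma 2.1, twists in spherical objects of $\mathcal M_p$ belong to $B$. The twist triangle commutes with pullback to $X_p$. So for every $\beta_p\in B_p$ there is $\beta\in B$ with $(\beta E)_p\cong\beta_pE_p$ that does not change $E$ away from $g^{-1}(p)$.

For $\theta\in\delta^\perp$, call $V\in\mathcal M$ *$\theta$-semistable* if $\theta(V)=0$ and $\theta\leq0$ on its submodules. It is *stable* if it is nonzero and the inequality is strict on nonzero proper submodules. The semistable modules form an abelian subcategory whose simple objects are the stable modules. Put
$$\theta_C(E)=-\sum_j(-1)^j\operatorname{length}\mathcal H^j(E)_\eta .$$
Thus $\theta_C\in\delta^\perp$, $\theta_C(S_c)=-1$, and $\theta_C(S_i)=0$ for $i\ne0,c$.

**Lemma 2.2.** The simple objects of $\mathcal M_p$ are $\theta_C$-stable. Hence $\mathcal M_p$ is a Serre subcategory of the category of $\theta_C$-semistable modules.

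*Proof.* This is clear for the $S_i$ with $C_i\subset g^{-1}(p)$. The remaining simple $V$ is a skyscraper sheaf if $p$ is smooth, and is $\omega_{Z_p}[1]$ otherwise. It satisfies $\theta_C(V)=0$ and has $S_0$ as a composition factor exactly once.

We have $\operatorname{Hom}(V,S_i)=0$ for $i\ge1$. So every nonzero quotient of $V$ has $S_0$ as a factor, and no proper submodule does.

For $i\neq0,c$ we also have $\operatorname{Hom}(S_i,V)=0$: either $S_i$ is another simple of $\mathcal M_p$, or the supports are disjoint. Therefore every nonzero proper submodule contains $S_c$, and has $\theta_C<0$. ∎

## 3. Intermediate hearts

In this section $r\ge1$, and $\mathcal K=\langle\mathcal F,\mathcal T[-1]\rangle$ is intermediate.

**Lemma 3.1.**

1. Either $\mathcal K$ is reachable and a fixed power of $\mathfrak m$ annihilates $\mathcal T$, or some nonzero $\theta\in\delta^\perp$ is $\le0$ on $\mathcal F$.
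2. Either $\mathcal K[1]$ is reachable, or some nonzero $\theta'\in\delta^\perp$ is $\ge0$ on $\mathcal T$.

*Proof.* Start with $\mathcal A_0=\mathcal M$. Let $(\mathcal T_n,\mathcal F_n)$ be the torsion pair of $\mathcal K$ in $\mathcal A_n$. If $\mathcal T_n\ne0$, it contains a simple object $L_n$ of $\mathcal A_n$, and we set $\mathcal A_{n+1}=\tau_{L_n}\mathcal A_n$. By (2.3) the process can continue.

Suppose it stops at step $n$. Then $\mathcal K=\mathcal A_n$. Each object of $\mathcal T_j$ is an extension of an object of $\mathcal T_{j+1}$ by a sum of copies of $L_j$. The ideal $\mathfrak m$ kills $L_j$, since $\operatorname{End}L_j=\mathbb C$. Hence $\mathfrak m^n$ kills $\mathcal T$.

Suppose it never stops. Let $\lambda_n$ be minus the length function of $\mathcal A_n$, viewed as an integral functional on $K_0(\mathcal D)$. It is $\le0$ on $\mathcal F\subset\mathcal F_n$, and $\lambda_n(\delta)$ is independent of $n$. For $j<n$ we have $L_j[-1]\in\mathcal F_n$, so $\lambda_n(L_j)>0>\lambda_j(L_j)$. Thus the $\lambda_n$ are distinct, and $\|\lambda_n\|\to\infty$. Any limit point of $\lambda_n/\|\lambda_n\|$ is a suitable $\theta$.

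Part (2) is dual: use simples in $\mathcal F_n$, inverse twists, and the length functions themselves. ∎

**Lemma 3.2.** Let $\theta\in\delta^\perp$ be $\leq0$ on $\mathcal F$. After transporting $\mathcal K$ and $\theta$ by an element of $B$, we may assume that $\theta(S_i)\le0$ for all $i\ge1$, with $\mathcal K$ still intermediate and $\theta\le0$ on $\mathcal F$. Any inequality $\theta'\ge0$ on $\mathcal T$ is also preserved.

*Proof.* If $i\geq1$ and $\theta(S_i)>0$, then $S_i\notin\mathcal F$, so $S_i\in\mathcal T$. By (2.3), transport by $\tau_i^{-1}$ preserves all the hypotheses. It reflects $\theta$, and so lowers the number of positive roots of $\Delta$ on which $\theta$ is positive. ∎

**Proposition 3.3.** If neither $\mathcal K$ nor $\mathcal K[1]$ is reachable, there are $\beta\in B$ and an exceptional curve $C$ such that $\beta\mathcal O_C(n)\in\mathcal K$ for all $n\in\mathbb Z$.

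*Proof.* By Lemma 3.1, it suffices to derive the conclusion from the following hypothesis:

$(*)$ There are nonzero $\theta,\theta'\in\delta^\perp$ with $\theta\le0$ on $\mathcal F$ and $\theta'\ge0$ on $\mathcal T$.

We do so by induction on $r$.

Every object of $\mathcal F$ is filtered by bricks in $\mathcal F$, as one sees by repeatedly taking the kernel and image of a nonzero noninvertible endomorphism. By (2.1), the cone $\{\theta\in\delta^\perp:\theta\le0\text{ on }\mathcal F\}$ is therefore cut out by roots of $\Delta$. It is nonzero, so it contains a ray of the Weyl fan. Choose $\theta$ on such a ray. By Lemma 3.2 and rescaling, we may assume $\theta=\theta_C$ for some $C=C_c$.

*Case 1: $\theta\ge0$ on $\mathcal T$.* We show that $\mathcal O_C(n)\in\mathcal K$ for all $n$. The simple object $S_c=\mathcal O_C(-1)$ has $\theta<0$, so it lies in $\mathcal F$. There are exact sequences in $\mathcal M$
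$$0\to S_c\to\mathcal O_C(n)\to Q\to0\quad(n\ge0),$$
$$0\to S_c\to Q\to\mathcal O_C(n)[1]\to0\quad(n\le-2).$$
Here $Q$ is a sum of skyscrapers at distinct points of $C$ that lie on no other $C_i$. These skyscrapers are $\theta$-stable by Lemma 2.2.

For $n\ge0$, let $V$ be the torsion part of $\mathcal O_C(n)$. Then $\theta(V)\ge0$, while $\theta\le0$ on both $V\cap S_c$ and the image of $V$ in $Q$. Thus $V\cap S_c=0$, and $V$ is a sum of skyscrapers. Since $\operatorname{Hom}(\mathcal O_x,\mathcal O_C(n))=0$, we get $V=0$. So $\mathcal O_C(n)\in\mathcal F$.

For $n\le-2$, the torsion-free quotient of $\mathcal O_C(n)[1]$ is a quotient of $Q$ with $\theta\le0$. It is therefore a sum of skyscrapers. It vanishes, because $\operatorname{Hom}(\mathcal O_C(n)[1],\mathcal O_x)=0$. So $\mathcal O_C(n)[1]\in\mathcal T$.

*Case 2: some $M\in\mathcal T$ has $\theta(M)<0$.* Then $\theta'$ is not a positive multiple of $\theta$. It is not a negative multiple either: that would give $\theta\leq0$ on all of $\mathcal M$, whereas $\theta(S_0)>0$. So $\theta'(S_i)\ne0$ for some $i\ne0,c$. Put $p=g(C_i)$.

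Let $V\in\mathcal M_p$ have torsion part $tV$. Then $\theta(tV)\le0$ by semistability, and $\theta(V/tV)\le0$ because $V/tV\in\mathcal F$. Both values are therefore zero. By Lemma 2.2, $tV$ and $V/tV$ lie in $\mathcal M_p$. Hence
$$(\mathcal T_p,\mathcal F_p)=(\mathcal T\cap\mathcal M_p,\ \mathcal F\cap\mathcal M_p)$$
is a torsion pair in $\mathcal M_p$.

We check $(*)$ for this pair. The restriction of $\theta'$ is nonzero, and is $\geq0$ on $\mathcal T_p$.

For the other functional, note that $\theta(M)<0$ forces $\mathcal H^0(M)_\eta\ne0$. Since $p\in g(C)$, the module $H^0(M_p)$ has infinite length. By (Y2), $H^j(M_p)=0$ for $j>0$, and
$$\operatorname{Hom}(H^0(M_p),V)=\operatorname{Hom}(M,V)=0\qquad(V\in\mathcal F_p).$$
So every quotient $H^0(M_p)/\mathfrak m_p^kH^0(M_p)$ lies in $\mathcal T_p$. By Nakayama's lemma, no fixed power of $\mathfrak m_p$ kills all of them. Lemma 3.1(1), applied to $X_p$, now supplies the second functional.

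By induction, $\langle\mathcal F_p,\mathcal T_p[-1]\rangle\subset\mathcal K$ contains all $\beta_p\mathcal O_{C'}(n)$ for some $\beta_p\in B_p$ and some exceptional curve $C'$ of $X_p$. Now apply (Y3). ∎

## 4. The reduction theorem

For $E\in D^b(X)$ and a heart $\mathcal K\subset\mathcal D$, put
$$a_{\mathcal K}(E)=\inf\{i:\operatorname{Hom}(V,E[i])\ne0\text{ for some }V\in\mathcal K\},$$
$$b_{\mathcal K}(E)=\sup\{i:\operatorname{Hom}(E,V[-i])\ne0\text{ for some }V\in\mathcal K\}.$$
We omit the subscript when $\mathcal K=\mathcal M$. Then
$$a(E)=\inf\{i:H^i_{\mathfrak m}(E)\ne0\}=\operatorname{depth}_RE,\qquad b(E)=\sup\{i:H^i(E)\ne0\}.$$
For $E\in\mathcal D$, the number $a(E)$ is simply the lowest cohomological degree.

The *width* of $E\ne0$ is $b(E)-a(E)$. If $\mathcal K$ is a shift of $\beta\mathcal M$, then $b_{\mathcal K}(E)-a_{\mathcal K}(E)$ is the width of $\beta^{-1}E$.

The restriction of an object of $\mathcal D$ to a chart usually has noncompact support. We therefore need a class of objects that is stable under restriction to charts.

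**Definition.** An object $E\in D^b(X)$ is *pure* if $\operatorname{Supp}E\ne X$ and $\operatorname{Ext}^i(E,E)$ has no nonzero $\mathfrak m$-power torsion for any $i\le0$.

Put $I(E)=\{i:\mathcal H^i(E)|_U\ne0\}$. Both purity and $I(E)$ are invariant under $B$. If $E\neq0$ is pure, then $I(E)\ne\emptyset$, since otherwise $\mathrm{id}_E$ would be $\mathfrak m$-power torsion. With $u=\min I(E)$ and $v=\max I(E)$, we have
$$a(E)\le u+1,\qquad b(E)\ge v.\tag{4.1}$$

The second inequality is clear. For the first, let $\mathbb D=R\mathcal Hom(-,\omega[2])$ on $\operatorname{Spec}R$ or on $Y$, and let $\sup$ denote top cohomological degree. We use two facts:

- By local duality, the depth of a complex $F$ at a closed point $p$ is $-\sup(\mathbb DF)_p$.
- Suppose that, at a codimension-one point, $F$ has finite-length cohomology with lowest degree $j$. Then $\mathbb DF$ has top degree $-j-1$ there.

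Together they give (4.1). Call a pure object *tight* if it is zero or if equality holds in both parts of (4.1).

**Theorem 4.1.**

1. If $E$ is pure, then $\beta E$ is tight for some $\beta\in B$.
2. If $E\in\mathcal D$ satisfies $\operatorname{End}E=\mathbb C$ and $\operatorname{Ext}^{<0}(E,E)=0$, then $\beta E\in\mathcal M[n]$ for some $\beta\in B$ and $n\in\mathbb Z$.

The proof uses four lemmas.

**Lemma 4.2.** Put $a=a(E)$ and $b=b(E)$. Suppose that either $E$ is pure and not tight, or $E\in\mathcal D$ has $\operatorname{Ext}^{<0}(E,E)=0$ and $a<b$. Then some intermediate heart $\mathcal K$ satisfies $a_{\mathcal K}(E)\ge a$ and $b_{\mathcal K}(E)\le b-1$.

*Proof.* Let $M=H^b(E)$ and $N=H^a_{\mathfrak m}(E)$. By truncation, $\operatorname{Hom}(E,R\Gamma_{\mathfrak m}E[a-b])=\operatorname{Hom}_\Pi(M,N)$. The local cohomology triangle gives an exact sequence
$$\operatorname{Ext}_U^{a-b-1}(E,E)\to\operatorname{Hom}_\Pi(M,N)\to\operatorname{Ext}^{a-b}(E,E).$$
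The middle term is $\mathfrak m$-power torsion.

In the first case $a-b\le u-v\le0$. The left term then vanishes for degree reasons, and the right term has no $\mathfrak m$-power torsion. In the second case both outer terms vanish. Thus $\operatorname{Hom}(M,N)=0$ in either case.

Let $\mathcal T=\{V\in\mathcal M:\operatorname{Hom}(V,N)=0\}$ and $\mathcal F=\mathcal T^\perp$. All finite-length quotients of $M$ lie in $\mathcal T$, so $\operatorname{Hom}(M,\mathcal F)=0$. Hence
$$\operatorname{Hom}(\mathcal T,E[a])=0=\operatorname{Hom}(E,\mathcal F[-b]).$$
These vanishings give the required bounds for $\mathcal K=\langle\mathcal F,\mathcal T[-1]\rangle$. ∎

In the next three lemmas, $C,\eta,Y,\mathcal L$ are as in §2.3, and $\operatorname{Supp}E\ne X$.

**Lemma 4.3.** If a heart $\mathcal K$ contains all $\mathcal O_C(n)$, then the cohomology of $E_\eta$ lies in degrees $[a_{\mathcal K}(E),b_{\mathcal K}(E)]$.

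*Proof.* We may assume $E_\eta\ne0$. Its cohomology has finite length over $\mathcal O_{X,\eta}$. Let $c_-$ and $c_+$ be its lowest and highest degrees, and let $\iota:C\to X$ be the inclusion. Then $\mathcal H^{c_+}(L\iota^*E)$ and $\mathcal H^{c_-}(\iota^!E)$ have positive rank.

Complexes on $C\cong\mathbb P^1$ split into their cohomology sheaves. By adjunction, $\operatorname{Hom}(E,\mathcal O_C(n)[-c_+])\ne0$ for $n\gg0$, and $\operatorname{Hom}(\mathcal O_C(n),E[c_-])\ne0$ for $n\ll0$. ∎

**Lemma 4.4.** Every $E_p$ is pure in each of the following cases:

- $E$ is pure;
- $E$ is as in Theorem 4.1(2) and is not supported in a single fibre of $g$.

*Proof.* Let $\mathcal E^i=R^ig_*R\mathcal Hom(E,E)$. Its completed stalk at $p$ is $\operatorname{Ext}^i(E_p,E_p)$. So we must show that, for $i\le0$, no nonzero section of $\mathcal E^i$ is supported at $p$.

Since $H^{\ge2}(Y,-)=0$, there is an exact sequence
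$$0\to H^1(Y,\mathcal E^{i-1})\to\operatorname{Ext}^i(E,E)\to H^0(Y,\mathcal E^i)\to0.$$
Its first term has finite length. A nonzero section supported at $p$ therefore lifts to nonzero $\mathfrak m$-power torsion. This settles the first case.

In the second case, $H^0(Y,\mathcal E^i)=0$ for $i<0$. The space $H^0(Y,\mathcal E^0)$ is spanned by the identity, whose support $g(\operatorname{Supp}E)$ is not a single point. ∎

**Lemma 4.5.** Let $a,b$ be integers such that $E_\eta$ has cohomology only in degrees $[a,b-1]$.

1. If $a(E_p)\ge a$ and $b(E_p)\le b-1$ for all $p$, then $E\otimes\mathcal L^n$ satisfies the same two bounds for $n\gg0$.
2. If $a(E_p)\ge a+1$ and $b(E_p)\le b$ for all $p$, then $E\otimes\mathcal L^n$ satisfies the same two bounds for $n\ll0$.

*Proof.* A coherent sheaf on $Y$ that vanishes at $\eta$ has support finite over $R$, so it has no $H^1$. Together with Serre vanishing, this gives, for $F\in D^b(Y)$,
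$$\sup R\Gamma(F\otimes\mathcal L^n)\le\begin{cases}\max(\sup F,\ \sup F_\eta+1)&\text{for all }n,\\ \sup F&\text{for }n\gg0.\end{cases}\tag{4.2}$$
Take $F=E_Y$. By (Y1) and the two facts following (4.1),
$$\sup F=\max_pb(E_p),\qquad\sup F_\eta\le b-1,$$
$$\sup\mathbb DF=-\min_pa(E_p),\qquad\sup(\mathbb DF)_\eta\le-a-1.$$
By Grothendieck duality and local duality over $R$,
$$b(E\otimes\mathcal L^n)=\sup R\Gamma(F\otimes\mathcal L^n),\qquad -a(E\otimes\mathcal L^n)=\sup R\Gamma(\mathbb DF\otimes\mathcal L^{-n}).$$
Apply (4.2) to $F$ and to $\mathbb DF$. ∎

*Proof of Theorem 4.1.* We prove both parts by induction on $r$.

The width is bounded below on the orbit of $E$: by (4.1) in part (1), and by $0$ in part (2). Replace $E$ by an object of minimal width in its orbit, and put $a=a(E)$, $b=b(E)$. Suppose the conclusion fails for $E$.

Take $\mathcal K$ from Lemma 4.2. By minimality, $\mathcal K$ is not a shift of a reachable heart. If $r=0$, the only intermediate hearts are $\mathcal M$ and $\mathcal M[-1]$, which is a contradiction.

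If $r\ge1$, Proposition 3.3 gives $\beta$ and $C$ with $\mathcal O_C(n)\in\beta^{-1}\mathcal K$ for all $n$. Put $E'=\beta^{-1}E$. By Lemma 4.3, $E'_\eta$ has cohomology only in degrees $[a,b-1]$.

*Part (1).* Every $E'_p$ is pure by Lemma 4.4. At smooth points of $Y$ it is tight, by the case $r=0$. At the finitely many singular points, apply induction and (Y3). We obtain $E''$ in the orbit of $E$ such that $E''_\eta\cong E'_\eta$ and every $E''_p$ is tight.

A nonclosed point of $\operatorname{Spec}\widehat{\mathcal O}_{Y,p}$ maps either to $\eta$ or into $U$. Hence $I(E''_p)\subset I(E)\cup[a,b-1]$, and tightness gives
$$a(E''_p)\ge\min(u,a)+1,\qquad b(E''_p)\le\max(v,b-1).$$
Recall that $a\le u+1$ and $b\ge v$, and that at least one of these inequalities is strict. If $b>v$, then Lemma 4.5(1) applies to $E''$. If $a\le u$, then Lemma 4.5(2) applies. In either case some $E''\otimes\mathcal L^n$ has width less than $b-a$. This object lies in the orbit of $E$, a contradiction.

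*Part (2).* If $E'$ is supported in one fibre $g^{-1}(p)$, then induction and (Y3) move it into a shift of $\mathcal M_p\subset\mathcal M$. This contradicts minimality.

Otherwise every $E'_p$ is pure by Lemma 4.4, and we construct $E''$ as above. Now $I(E''_p)\subset[a,b-1]$. So Lemma 4.5(1) again lowers the width, a contradiction. ∎

## 5. Proof of Theorem A

**(1)** Combine Theorem 4.1(2) with Lemma 2.1.

**(2)** Assume $P\ne0$, and put $G=R\operatorname{Hom}(P,P)$. Since $\omega_X$ is trivial, Grothendieck duality gives $G\cong R\operatorname{Hom}_R(G,R)$. By hypothesis $G$ lies in degrees $\le0$, so its dual lies in degrees $\ge0$. Hence $G$ is a module with $\operatorname{Ext}^{>0}_R(G,R)=0$. That is, $G$ is a nonzero maximal Cohen–Macaulay module.

The local rings of $U$ at its closed points are discrete valuation rings. Over such a ring, a complex with no self-extensions in nonzero degrees is a free module placed in one degree. Since $G$ has positive rank, after a shift $P|_U$ is a nonzero vector bundle.

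Choose $0\ne t\in\mathfrak m$ and let $E=\operatorname{Cone}(t:P\to P)$. Then
$$R\operatorname{Hom}(E,E)\cong G/tG\oplus(G/tG)[-1],$$
and $G/tG$ has depth one. So $E$ is pure, with $I(E)=\{0\}$. Theorem 4.1(1) gives $\beta$ such that $\beta E=\operatorname{Cone}(t:\beta P\to\beta P)$ has depth $1$ and top degree $0$. Therefore $\beta P$ has depth $2$ and top degree $0$.

View $\beta P$ on the cover, as a $\Gamma$-equivariant complex over the regular ring $A$. By the Auslander–Buchsbaum formula for complexes, it is a free $A$-module in degree $0$. Averaging over $\Gamma$ shows that it is projective over $\Lambda$.

**(3)** Let $\mathcal A$ be a finite-length heart. Its simples $L_j$ give a basis of $K_0(\mathcal D)$, so there are finitely many. We use a construction of Rickard [Ri] in $D(\operatorname{Mod}\Pi)$, where all objects of $D^b(X)$ are compact. Put $J_0=\bigoplus_jL_j$ and
$$W_n=\bigoplus_{j,\ t\ge1}\operatorname{Hom}(L_j[-t],J_n)\otimes L_j[-t],\qquad J_{n+1}=\operatorname{Cone}(W_n\to J_n).$$
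Let $J=\operatorname{hocolim}J_n$.

The maps $\operatorname{Hom}(L_j[-t],J_n)\to\operatorname{Hom}(L_j[-t],J_{n+1})$ vanish for $t\ge1$. They are bijective for $t\le0$. Indeed, $\operatorname{Hom}(L_j[-t],W_n)=0$ for such $t$, and $\operatorname{Hom}(L_j[-1],W_n)\to\operatorname{Hom}(L_j[-1],J_n)$ is bijective. Hence $R\operatorname{Hom}(L_j,J)=\mathbb C$.

Each $J_n$ lies in $\langle L_j[-t]:t\ge0\rangle$. So $J$ is bounded below, with $\mathfrak m$-power torsion cohomology. Each $R\operatorname{Hom}(S_i,J)$ is finite-dimensional, since the $L_j$ generate $\mathcal D$. The minimal injective resolution of $J$ is therefore a bounded complex of finite sums of injective hulls of simples.

By Matlis duality $(-)^*$, we can write $J=R\operatorname{Hom}(P,\Pi)^*$ for a perfect complex $P$. Then $\operatorname{Hom}(-,J)\cong\operatorname{Hom}(P,-)^*$. It follows that $R\operatorname{Hom}(P,L_j)=\mathbb C$, and that for $i>0$,
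$$\operatorname{Hom}(P,P[i])^*=\operatorname{Hom}(P[i],J)=\operatorname{colim}_n\operatorname{Hom}(P,J_n[-i])=0.$$
By (2), after twisting and shifting $\mathcal A$ we may assume that $P$ is projective.

For $V\in\mathcal D$, the dimension of $\operatorname{Hom}(P,V[i])$ is the length of the $i$-th $\mathcal A$-cohomology of $V$. Taking $V=S_0,\dots,S_r$ shows that $P$ is a generator. Thus
$$\mathcal A=\{V\in\mathcal D:\operatorname{Hom}(P,V[i])=0\text{ for }i\ne0\}=\mathcal M.$$

**(4)** Let $\sigma$ be a locally finite stability condition with central charge $\zeta$. By (2.1), the charges of stable objects lie in
$$\Omega=\big(\zeta(\Delta\cup\{0\})+\mathbb Z\zeta(\delta)\big)\setminus\{0\}.$$
This set is bounded away from $0$. Its directions can accumulate only at those of $\pm\zeta(\delta)$, and it is finite if $\zeta(\delta)=0$. After rotating $\sigma$ by the $\mathbb C$-action, there is therefore $\varepsilon>0$ with $|\operatorname{Im}z|\ge\varepsilon$ for all $z\in\Omega$.

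Every nonzero object of the heart of $\sigma$ is a finite extension of stable objects, so it has $\operatorname{Im}\zeta\ge\varepsilon$. Hence the heart has finite length.

By (3), a twist and a shift move $\sigma$ into the set of stability conditions with heart $\mathcal M$ and $\operatorname{Im}\zeta(S_i)>0$ for all $i$. This set is connected. The component containing it is preserved by $B$ [Br, Theorem 1.3]. It is also preserved by the connected group $\mathbb C$, whose action includes the shifts. So $\sigma$ lies in this component. ∎

## 6. Autoequivalences

*Proof of Corollary C.* Let $\Phi$ be given by a two-sided tilting complex. By Theorem A(2), we may assume that $\Phi(\Lambda)$ is projective. Then $\Phi$ is a Morita equivalence.

It induces an automorphism of the centre $R$. The punctured spectrum of $A$ is the universal étale cover of $U$, so this automorphism lifts to an automorphism of $A$ normalising $\Gamma$. We may therefore assume that $\Phi$ is $R$-linear.

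Regard $\Phi$ as an autoequivalence of the category of reflexive $R$-modules. The module $\Phi R$ has endomorphism ring $R$, so it has rank one and corresponds to a character of $\Gamma$. The natural isomorphism $M\cong\operatorname{Hom}_R(\Phi R,\Phi M)$ gives $\Phi M\cong(M\otimes\Phi R)^{\vee\vee}$. Thus $\Phi$ is tensoring by that character. ∎

The next result is the analogue, for all types, of the Key Proposition of [IU].

**Proposition 6.1.** For every autoequivalence $\Phi$ of $\mathcal D$, there are $\beta\in B$ and $n\in\mathbb Z$ such that $\Phi\beta$ sends each skyscraper $\mathcal O_x$ to some $\mathcal O_y[n]$.

*Proof.* By Theorem A(3), some $\Psi=\beta^{-1}\Phi^{-1}[n]$ preserves $\mathcal M$. It therefore fixes $\delta$.

The heart $\operatorname{coh}_ZX$ is intermediate. The functional $\theta_0=\sum_i\theta_{C_i}$ is $\le0$ on this heart and vanishes on no real root. So $\mathcal K=\Psi(\operatorname{coh}_ZX)$ and $\theta=\theta_0\Psi^{-1}$ have the same properties. By Lemma 3.2, after changing $\beta$ we may assume in addition that $\theta(S_i)<0$ for all $i\ge1$. The new $\Psi$ still fixes $\delta$.

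As in Lemma 2.2, proper submodules of $\mathcal O_x$ have no factor $S_0$. The nonzero ones thus have $\theta<0$, whereas $\theta\ge0$ on $\mathcal T$. Hence $\mathcal O_x$ lies in $\mathcal F$ or in $\mathcal T$.

So $\Psi^{-1}\mathcal O_x$ or $\Psi^{-1}\mathcal O_x[-1]$ is a sheaf. No sheaf has class $-\delta$, and a sheaf of class $\delta$ is a skyscraper. Therefore $\Psi^{-1}\mathcal O_x\cong\mathcal O_y$ for some $y$. ∎

*Proof of Theorem B.* We follow the reduction in [IU, §2.3].

Let $\pi:\Sigma\to\Sigma_0$ be the minimal model. A curve with $K_\Sigma\cdot C=0$ also has $\pi^*K_{\Sigma_0}\cdot C=0$. By the Hodge index theorem and adjunction, these curves are exactly the $(-2)$-curves, and they form finitely many disjoint ADE configurations $Z_1,\dots,Z_s$.

Let $\Phi$ be an autoequivalence. By the proof of [Ka, Theorem 2.3], as used in [IU, §2.3], the support of its Fourier–Mukai kernel contains the graph of an automorphism of $\Sigma$. We may assume that this automorphism is the identity.

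Then $\operatorname{Supp}\Phi(\mathcal O_x)$ is connected and contains $x$. Since $\Phi(\mathcal O_x)\otimes\omega_\Sigma\cong\Phi(\mathcal O_x)$, every curve in this support has $K_\Sigma\cdot C=0$. Thus the kernel is supported on the union of the diagonal and the sets $Z_j\times Z_j$. This has two consequences:

- For $x\notin\bigcup Z_j$, the object $\Phi(\mathcal O_x)$ is a shift of $\mathcal O_x$ [Hu, Lemma 4.5].
- $\Phi$ restricts to an autoequivalence of each $D^b_{Z_j}(\Sigma)$.

The category $D^b_{Z_j}(\Sigma)$ depends only on the formal neighbourhood of $Z_j$, so it is the category $\mathcal D$ of the corresponding type. Apply Proposition 6.1 for each $j$, and use Lemma 2.1. After composition with twists in sheaves $\mathcal O_C(m)$ and their inverses, $\Phi$ sends every skyscraper to a shifted skyscraper.

The shift is locally constant in the point, hence constant. Such an equivalence is a composite of a shift, an automorphism and tensoring by a line bundle [Hu, Corollaries 5.23 and 6.14]. ∎

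## 7. Simple connectedness

Let $\mathrm{Br}$ be the Artin group of the affine diagram, and let $\rho:\mathrm{Br}\to B$ be the natural surjection. Type A is treated in [IUU], so assume type D or E.

Enlarge the diagram by two vertices $f$ and $o$, each joined to every other vertex. Let $\mathsf Z$ be the graded zigzag algebra of the enlarged graph. The group $\mathrm{Br}$ acts on the bounded homotopy category of graded projective $\mathsf Z$-modules by twists in $P_0,\dots,P_r$. We use the following statement from the preprint [O]. It is the stabiliser identity of [O, §1.2] for the empty parabolic subgroup, and I have not reproved it.

**(F)** If $w\in\mathrm{Br}$ and $wP_f\simeq P_f$, then $w=1$.

**Corollary 7.1.** Given (F), the map $\rho$ is an isomorphism and $\operatorname{Stab}(\mathcal D)$ is contractible. Moreover,
$$\operatorname{DPic}_R(\Pi)\cong(\mathrm{Br}\rtimes\operatorname{Out}_R\Pi)\times\mathbb Z,$$
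as Iyama and Reiten asked.

*Proof.* We show that $\rho(w)\mathcal M=\mathcal M$ implies $w=1$, adapting the argument in the closing remark of [Br].

The linear complexes form a finite-length heart, with simples $P_i\langle k\rangle[k]$. Let $\mathcal N$ be its Serre subcategory on the original vertices. By Koszul duality, $R\operatorname{End}(\bigoplus S_i)$ is formal, and its cohomology is the zigzag algebra of the affine diagram [HK]. Totalisation therefore gives a functor to $\mathcal D$ from the triangulated category generated by $\mathcal N$. It intertwines the twists and sends simples to simples, so it preserves cohomological amplitude. Hence $\rho(w)\mathcal M=\mathcal M$ implies $w\mathcal N=\mathcal N$.

It follows that
$$\operatorname{Hom}(V,wP_f[n])=0=\operatorname{Hom}(wP_f,V[n])\qquad(V\in\mathcal N,\ n\le0).$$
By the twist triangles, all composition factors of the cohomology of $wP_f$ lie in $\mathcal N$, except for one copy of $P_f$ in degree $0$. The vanishing for $n<0$ puts $wP_f$ in the heart. The vanishing for $n=0$ then forces $wP_f\simeq P_f$. By (F), $w=1$.

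By Theorem A(4) and [Br, Theorem 1.3], $\operatorname{Stab}(\mathcal D)$ is now the universal cover of $\hat{\mathfrak h}^{\rm reg}/\hat W$. This space is the product of $\mathbb C^*$ and the orbit space of the complexified affine arrangement complement. It is aspherical by [PS], so its universal cover is contractible.

Finally, Theorem A(2) shows that $B$, $\operatorname{Out}_R\Pi$ and the shift generate $\operatorname{DPic}_R(\Pi)$. The group $\operatorname{Out}_R\Pi$ permutes the $S_i$, so it normalises $B$. It preserves $\mathcal M$, so it meets $B$ trivially. Restriction to $U$ shows that their product contains no nonzero shift. ∎
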